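\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem*{Thm-nonumber}{Theorem}
\newtheorem{Thm}{Theorem}[subsection]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\numberwithin{equation}{subsection}

\def\C{\mathbb{C}}
\def\P{\mathbb{P}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\EE{\mathcal{E}}
\def\FF{\mathcal{F}}
\def\OO{\mathcal{O}}
\def\ZZ{\mathcal{Z}}
\def\Mbar{\overline{M}}
\def\ch{\operatorname{ch}}
\def\Dind{D_{\mathrm{ind}}}
\def\Dspl{D_{\mathrm{spl}}}

\begin{document}

\title{Kodaira dimension of Hurwitz spaces of Galois covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a finite group generated by a conjugacy class $c$ of involutions. We give a criterion, in terms of the non-commuting graph of $c$, for the moduli space of $G$-covers of $\P^1$ with $n$ unordered branch points of type $c$ to be of general type for all large $n$.

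The criterion holds whenever $c$ is large and $G/Z(G)$ is not generalized dihedral. In particular it holds for every class of involutions in all but finitely many non-abelian simple groups.
\end{abstract}

\maketitle

\section{Introduction}

We determine the Kodaira dimension of Hurwitz spaces of Galois covers of $\P^1$ with many branch points of order two. The argument is uniform in the Galois group and does not use the classification of finite simple groups.

The canonical class of a Hurwitz space is a combination of boundary divisors, and its coefficient is negative where two branch points with commuting monodromy collide. We construct two pseudoeffective classes that are able to absorb these negative terms. Neither is sufficient alone, but a combination of the two is, provided that a graph attached to the group has a large enough spectral gap.

\subsection{Introduction to $H_n(G,c)$}
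Let $G$ be a finite group generated by a conjugacy class $c$ of involutions. We write $H_n(G,c)$ for the coarse moduli space of connected $G$-covers $X\to\P^1$ with $n$ branch points, all with local monodromy in $c$. The branch points are \emph{unordered}, and covers are taken up to automorphisms of $\P^1$. Thus every component of $H_n(G,c)$ is a finite cover of $M_{0,n}/S_n$.

It is an old problem to decide when such spaces are unirational, and more generally to find their Kodaira dimension. For transpositions in $S_d$ this asks whether the general $d$-sheeted cover can be written down with free parameters. For other groups the question comes from the inverse Galois problem. If $G$ has trivial center, rational points on Hurwitz spaces (before dividing by $\mathrm{PGL}_2$) give regular realizations of $G$ over $\Q(t)$, see \cite{FV}, and unirationality is the standard source of such points.

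\subsection{Methods and results}
The \emph{non-commuting graph} of $c$ has vertex set $c$, and $g,h$ are adjacent if $gh\ne hg$. It is regular, say of valency $v$. Let $\lambda$ be the smallest eigenvalue of its Laplacian on functions with sum zero.

\begin{Thm-nonumber}
Assume that $\lambda>9$ and $v>27$, and that $G$ is not generated by four elements of $c$ whose product is central. Then for all sufficiently large $n$, every irreducible component of $H_n(G,c)$ is of general type.
\end{Thm-nonumber}

This is theorem \ref{mainthm}. In the appendix we show that $\lambda\ge(|c|/32)^{1/3}$ and $v\ge|c|^{1/2}$ for every non-abelian $G$. This gives the following statement (corollary \ref{maincor}).

\begin{Thm-nonumber}
If $|c|>23328$ and $G/Z(G)$ is not generalized dihedral, then every component of $H_n(G,c)$ is of general type for all sufficiently large $n$. This applies to every class of involutions in all but finitely many non-abelian finite simple groups.
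\end{Thm-nonumber}

So none of these components is uniruled, and the Bombieri--Lang conjecture predicts that their points over a number field are never Zariski dense.

The first pseudoeffective class, constructed in section \ref{sect:index}, comes from the Hodge index theorem applied to the fixed divisors of the involutions $g\in c$. The second, constructed in section \ref{sect:twist}, measures the jumping of the splitting type of the bundles on $\P^1$ attached to irreducible representations of $G$. To find its order along the boundary we work on twisted curves, and twist by fractional multiples of the rational tails. Both constructions work on an arbitrary smooth model. This lets us treat the singularities of the moduli space together with its boundary, in section \ref{sect:main}.

\subsection{Relation to other work}
For transpositions in $S_d$, the Hurwitz spaces are unirational when $d\le5$ (see \cite{AC}), and for $d=6$ in many small genera \cite{Geiss}. When $d$ is large compared to the genus they dominate $M_g$, and the results of Harris and Mumford \cite{HM} apply. The closest earlier work we know is by Farkas and Mullane \cite{FM}, who prove maximality of the Kodaira dimension for stacks of simply branched covers with \emph{ordered} branch points. Ordering adds ramification along the divisor where two equal monodromies collide, which is the main obstacle here. We know of no earlier published result for general $G$ and large $n$.

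Our second class is a Galois version of the Maroni divisor, whose boundary behavior for simple covers is studied in \cite{GK}. It can also be seen as Malgrange's divisor \cite{Mal} of an isomonodromic family. Twisting by fractional multiples of tails, relative to one distinguished marking, is the device used by Bayer and Cadman \cite{BC} to compute Hodge eigenbundles of cyclic covers. Lemma \ref{lem:gaps} is a genus zero case of a result of Landesman and Litt \cite{LL}, going back to Bolibrukh. Applying the Hodge index theorem to lifts of a branch curve is an idea of Nori \cite{Nori}, and the vertical corrections are those of Zhang's admissible pairing \cite{Zhang}. The use of ages follows \cite{HM}.

\subsection{Notations and conventions}
We work over $\C$, and divisor classes have real coefficients. We write $\{x\}\in[0,1)$ for the fractional part of $x$, and $\|x\|$ for its distance to the nearest integer. Implied constants depend only on $G$.

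Set $\eta=1/|c|$. For $f\in\R^c$ let $|f|^2=\sum_g f(g)^2$. The adjacency matrix of the non-commuting graph is $A$, so its Laplacian is $v-A$.

On $\Mbar_{0,n}$, let $\Delta_S$ be the boundary divisor separating $S$ from its complement, and let $\Delta$ be the total boundary. Put $\psi=\sum_j\psi_j$ and $\kappa=K_{\Mbar_{0,n}}+\Delta$. Then $\kappa=\psi-\Delta$ is ample and each $\psi_j$ is effective. Moreover $\psi$ is the sum of the boundary divisors with coefficients $p(|S|)$, where
\[
p(k)=\frac{k(n-k)}{n-1};
\]
see \cite{KM}.

The braid group acts on $c^k$ by $\sigma_i\colon(g_i,g_{i+1})\mapsto(g_ig_{i+1}g_i^{-1},g_i)$. The full twist $\Theta$ acts as conjugation by $g_1\cdots g_k$. Since the $g_i$ are involutions, $\rho=g_1g_2$ satisfies
\begin{equation}\label{eq:sigma1}
\sigma_1^j(g_1,g_2)=(\rho^jg_1,\rho^jg_2).
\end{equation}

\section{The canonical class via boundary data}

\subsection{Divisors on a smooth model}\label{sect:data}
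Let $n\ge9$. Fix a component of $H_n(G,c)$, and a smooth projective model $Y$ of it that maps to $\Mbar_{0,n}/S_n$. The invariant classes $\psi$ and $\kappa$ descend to this quotient, and we use the same letters for their pull-backs to $Y$. The class $\kappa$ is big on $Y$.

Let $E\subset Y$ be a prime divisor. Choose a small disc with coordinate $t$, transversal to $E$ at a general point. After extracting a root of $t$, the covers over the punctured disc have an admissible limit $X_E\to C_E$, where $C_E$ is a stable $n$-pointed curve. To each node $\nu$ of $C_E$ we attach the following data.
\begin{itemize}
\item The \emph{length} $\ell_\nu\in\Q_{>0}$ is defined by the local equation $xy=t^{\ell_\nu}$.
\item The number $k=k_\nu\le n/2$ counts the markings on the smaller side of $\nu$. (In case of a tie, choose a side.)
\item On a nearby smooth fiber these $k$ points lie in a disc bounded by the vanishing cycle. Its monodromy is a tuple $(g_1,\dots,g_k)\in c^k$, unique up to braids and conjugation. Let $\Gamma_\nu$ be the subgroup it generates, and $m_\nu$ the order of $g_1\cdots g_k$.
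\item The function $f_\nu\in\R^c$ is the sum over $i$ of the uniform probability measures on the $\Gamma_\nu$-conjugacy classes of the $g_i$. It is non-negative, with sum $k$.
\end{itemize}
In this notation
\begin{equation}\label{eq:psikappa}
\psi=\sum_E\sum_\nu p(k_\nu)\ell_\nu E,\qquad
\kappa=\sum_E\sum_\nu (p(k_\nu)-1)\ell_\nu E.
\end{equation}

By properness of the stack of twisted covers \cite{ACV}, there is a smooth projective variety $Y'$, generically finite over $Y$, with a family $\pi\colon X\to Y'$ of admissible covers with ordered branch points. We may assume that all points over the markings are given by sections. The data above are defined for prime divisors of $Y'$ as well. For a divisor dominating $E$ they agree with those of $E$, except that lengths are multiplied by the ramification index.

Consider push-forward to $Y$, divided by the degree. It preserves pseudoeffectivity, and it takes an expression that is homogeneous of degree one in the lengths to the same expression on $Y$. So we may prove the results of sections \ref{sect:index} and \ref{sect:twist} on $Y'$, and we may replace $Y'$ by a further cover.

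\subsection{Discrepancies}
Let $Y_1$ be the normalization of a dominant component of $Y\times_{\Mbar_{0,n}/S_n}\Mbar_{0,n}$. It is Galois over $Y$. Let $P\subset Y_1$ be a prime divisor over $E$, with ramification index $e$. Its inertia group is generated by the permutation $\gamma\in S_n$ of the markings obtained by going once around $t=0$, and $\gamma$ acts on $C_E$.

Take a local generator $\Omega$ of $K_{\Mbar_{0,n}}+\Delta$ at the point $[C_E]$, regard it as a rational form on $Y_1$, and put $a_E=(\operatorname{ord}_P\Omega+1)/e$. The Hurwitz formula for $Y_1\to Y$ gives
\begin{equation}\label{eq:K}
K_Y=\kappa+\sum_E(a_E-1)E.
\end{equation}
If $C_E$ is smooth and $\gamma=1$, then $a_E\ge1$.

Recall that the \emph{age} of an operator with eigenvalues $e^{2\pi i\beta_j}$, $0\le\beta_j<1$, is $\sum\beta_j$.

\begin{Lem}\label{lem:age}
The number $a_E$ is at least the age of $\gamma$ on the cotangent space at $[C_E]$ of the boundary stratum containing this point. In particular $a_E\ge0$. If $a_E<1$, then:
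\begin{enumerate}
\item if $\gamma$ preserves a component of $C_E$ with more than $8$ special points, it acts trivially on it;
\item the total length of each $\gamma$-orbit of nodes is at least $1/24$.
\end{enumerate}
\end{Lem}

\begin{proof}
Complete the local equations $q_\nu$ of the boundary to a coordinate system by $\gamma$-eigenfunctions $y_j$. Up to a unit, $\Omega$ is $\prod y_j$ times the wedge product of all $d\log q_\nu$ and $d\log y_j$. This wedge product has at most a simple pole along $P$. Hence $a_E\ge\sum_j\operatorname{ord}_P(y_j)/e$, which is at least the age.

The cotangent space has one summand for each component $C'$. Suppose the orbit of $C'$ has $o$ elements. The age of $\gamma$ on the corresponding summands is at least the age of $\gamma^o$ on the summand of $C'$. Suppose $\gamma^o$ acts on $C'$ by a rotation $\zeta$ of order $d\ge2$, with $s\ge1$ free orbits of special points. The summand is the kernel of the surjection $\bigoplus_x T_x^*C'\to H^0(T_{C'})^*$, where $x$ runs over the special points. The target has eigenvalues $1,\zeta,\zeta^{-1}$, so the age is at least $s(d-1)/2-1$. If $a_E<1$, this forces $s(d-1)\le3$. Hence $d\le4$ and $sd+2\le8$, which proves (1).

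Now consider an orbit of $o$ nodes. The union of the corresponding boundary divisors has a local equation that is a $\gamma$-eigenfunction. Its eigenvalue is that of $\gamma^o$ on the tensor product of the two cotangent lines at one of the nodes. The element $\gamma^{2o}$ preserves both branches and rotates each with order at most $4$. So the eigenvalue is a $24$-th root of unity, and the total length is a positive element of $\frac1{24}\Z$.
\end{proof}

\subsection{Tails and braids}\label{sect:tails}
Suppose that $\gamma$ acts trivially on a component $C_0$ carrying more than $n/2$ markings. We call the connected components of the closure of $C_E\setminus C_0$ the \emph{tails}. Put three markings of $C_0$ at $0,1,\infty$. The others are then convergent Puiseux series $x_j(t)$, and a tail corresponds to a set of $k\ge2$ of them with a common limit. Going around $t=0$, these trace out a braid $\sigma$ on $k$ strands.

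\begin{Lem}\label{lem:fixed}
If the preimage of $C_0$ in $X_E$ is connected, the braid of each tail fixes its tuple $(g_1,\dots,g_k)$.
\end{Lem}

\begin{proof}
The monodromy around $t=0$ is represented by a homeomorphism supported in small discs around the common limits. It preserves the homomorphism from the fundamental group to $G$ up to conjugation by some $z\in G$. The fundamental group of the complement of the discs is fixed, and it surjects onto $G$ by assumption. So $z$ is central.
\end{proof}

Let $\ell$ be the length of the node joining a tail to $C_0$, and let $d$ be its denominator. Subtracting their average, we can write the points of the tail as $t^\ell z_j(t)$. The $z_j(0)$ take $h\ge2$ distinct values, which are the remaining special points of the first component of the tail. Here $\gamma$ acts by a rotation of order $d$, so $h\ge d$ and $h\equiv0$ or $1$ modulo $d$.

As coordinates on the configurations of these $h$ points modulo translation, use their centered elementary symmetric functions of degrees $2,\dots,h$. The one of degree $i$ transforms like $t^{-i\ell}$. Dividing by scaling removes a trivial eigenvalue, so lemma \ref{lem:age} gives
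\begin{equation}\label{eq:alpha}
a_E\ \ge\ \alpha:=\sum_{i=2}^h\{-i\ell\}.
\end{equation}
We claim that
\begin{equation}\label{eq:alphaell}
\alpha+\ell\ge1\quad\text{unless}\quad(\ell,h)=(\tfrac12,2)\ \text{or}\ (\tfrac13,3).
\end{equation}
This is clear for $\ell\ge1$. For $d\ge5$ we have $\alpha>(d-1)/2-1\ge1$. For $\ell=\frac12,\frac13,\frac23,\frac14,\frac34$, outside the two exceptions, $\alpha$ is at least $\frac12,1,\frac23,\frac34,\frac54$, respectively.

\section{The Hodge index class}\label{sect:index}

\subsection{Preparations}

\begin{Lem}\label{lem:hodge}
Let $\pi\colon\widetilde X\to B$ be a morphism of smooth projective varieties whose general fiber is a connected curve. Let $M$ be a divisor of degree zero on the general fiber. Then $-\pi_*(M^2)$ is pseudoeffective.
\end{Lem}

\begin{proof}
Choose a birational morphism $B'\to B$, with $B'$ smooth and projective, such that the main component $X'$ of $\widetilde X\times_BB'$ is flat over $B'$. The class computed on $B'$ pushes forward to the one on $B$. Its degree on a curve through a general point of $B'$ is $-M^2$ on the integral surface lying over that curve. This is non-negative by the Hodge index theorem. By \cite{BDPP}, a class that is non-negative on all curves through a general point is pseudoeffective.
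\end{proof}

\subsection{Construction of the class}
Fix a real number $\mu$ with $0<\mu<\lambda$, and define a $G$-invariant quadratic form on $\R^c$ by
\begin{equation}\label{eq:Q}
Q(f)=(v-\mu)|f|^2-\langle f,Af\rangle+\mu\eta\Bigl(\sum_g f(g)\Bigr)^2.
\end{equation}
It is positive semidefinite, and its kernel consists of the constants. On each basis vector $e_g$ it takes the value $Q_0=v-\mu+\mu\eta$.

\begin{Prop}\label{prop:ind}
There is a pseudoeffective class
\[
\Dind=Q_0\psi-\sum_E W_EE
\]
on $Y$ with the following properties.
\begin{enumerate}
\item $W_E\ge\sum_\nu\ell_\nu Q(f_\nu)$.
\item Suppose a component $C_0\subset C_E$ has $n_0$ markings and $s$ nodes, each of length at least $1/24$, and that its preimage in $X_E$ is disconnected. Then $W_E\ge\epsilon_Gn_0^2/s$, for a constant $\epsilon_G>0$ depending only on $G$, $c$ and $\mu$.
\end{enumerate}
\end{Prop}

\begin{proof}
We work on $Y'$. Let $R_g\subset X$ be the sum of the sections with stabilizer $\langle g\rangle$, and put $R=\sum_gR_g\otimes e_g$. We regard $R$ as a divisor with coefficients in the Euclidean space $(\R^c/\R,Q)$. All $R_g$ have the same degree, so $R$ has degree zero on the fibers. Over the $j$-th marking there are $|G|/2$ disjoint sections, each with cotangent class $\psi_j/2$. Hence
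\[
\pi_*(R^2)=-\tfrac{|G|}4\,Q_0\psi.
\]

Over the generic point of a prime divisor $E$, choose a vertical divisor $F_E$ such that $R+F_E$ has degree zero on every component of $X_E$. Its coefficients are a potential on the dual graph of $X_E$. Here each edge has resistance equal to its length, and the current entering at a vertex is the degree of $R$ on that component. Adding $F_E$ increases $\pi_*(R^2)$ by $E$ times the energy
\[
\sum_{\text{edges}}(\text{length})\cdot Q(\text{current}).
\]
Define $W_E$ to be $4/|G|$ times this energy. Extend the $F_E$ to a vertical divisor on a resolution of $X$. Then lemma \ref{lem:hodge}, applied to each coordinate in an orthonormal basis, shows that $\Dind$ is pseudoeffective.

For (1), fix a node $\nu$ and write $\Gamma=\Gamma_\nu$, $m=m_\nu$. The preimage of its smaller side has $|G|/|\Gamma|$ connected components. Each is attached by $|\Gamma|/m$ edges of length $\ell_\nu/m$. The total current through them is the degree of $R$ on that connected component, which is $\frac{|\Gamma|}2f_\nu$ up to the action of $G$. By Cauchy--Schwarz these edges contribute at least $\frac{|\Gamma|}4\ell_\nu Q(f_\nu)$ to the energy. Now sum over the connected components and over $\nu$.

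For (2), take a component over $C_0$. Its stabilizer is a proper subgroup, so it misses some element of $c$. The degree of $R$ on this component is therefore a non-negative function on $c$ that has a zero, and whose sum is at least $n_0$. The value of $Q$ on it is at least a constant times $n_0^2$. This current leaves through at most $|G|s$ edges of length at least $1/(24|G|)$, and we apply Cauchy--Schwarz again.
\end{proof}

\section{Twisting along tails}\label{sect:twist}

\subsection{Preparations}
Let $V$ be an irreducible representation of $G$, of dimension $r$. A cover $\varphi\colon X\to\P^1$ gives a vector bundle $\EE_V=(\varphi_*\OO_X\otimes V)^G$.

\begin{Lem}\label{lem:gaps}
For a general cover in any component of $H_n(G,c)$, consecutive integers in the splitting type of $\EE_V$ differ by at most one.
\end{Lem}

\begin{proof}
Let the branch points vary freely in a small open set $U\subset\C^n$ over which the splitting type is constant. The bundle $\EE_V$ on $\P^1\times U$ has a flat connection with logarithmic poles along the branch divisor. A gap of at least two defines a subbundle $\FF$, consisting of the summands above the gap. Consider its second fundamental form
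\[
\FF\otimes T_{\P^1\times U}(-\log)\to\EE_V/\FF.
\]
On a fiber, the logarithmic tangent bundle is the kernel of $T_{\P^1}\oplus\OO^n\to\bigoplus_j\C_{x_j}$. This map is surjective on global sections, so the kernel has no $H^1$ and all its summands have degree at least $-1$. The second fundamental form therefore vanishes, which contradicts the irreducibility of $V$.
\end{proof}

Put $N=4|G|$. After replacing $Y'$ by a cover, our $G$-torsor lives on a family of balanced twisted curves with stabilizers of order $N$ at all nodes and of order $2$ at the markings. (The map to $BG$ need not be representable.) Let $\pi\colon\ZZ\to Y'$ be obtained by forgetting the stack structure at the markings. We denote the markings by $x_1,\dots,x_n$ and the relative dualizing class by $\omega$. The bundle $\EE_V$ extends to $\ZZ$ as the push-forward of the flat bundle with fiber $V$.

We use the degree one part of Grothendieck--Riemann--Roch for twisted curves \cite{Chiodo,Tseng}. For a vector bundle $\EE$ on $\ZZ$ with ages $\beta_{\nu,i}\in[0,1)$ at the node $\nu$, it reads
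\begin{equation}\label{eq:GRR}
c_1(R\pi_*\EE)=\pi_*\bigl(\ch_2\EE-\tfrac12c_1(\EE)\,\omega\bigr)
-\frac12\sum_E\sum_{\nu,i}\beta_{\nu,i}(1-\beta_{\nu,i})\,\ell_\nu E.
\end{equation}
(The remaining term is a multiple of $\pi_*\omega^2+\Delta$, which is zero in genus zero.)

\subsection{The class of one representation}
Let $\chi$ be the character of $V$. For $g\in c$ put
\[
u=\frac14\Bigl(1-\frac{\chi(g)}r\Bigr),\qquad q=u\Bigl(\frac12-u\Bigr).
\]
So the $(-1)$-eigenspace of $g$ has dimension $2ur$.

Fix a marking $j$, and label each boundary divisor of $\Mbar_{0,n}$ by the side $S$ that does not contain $j$. Write $S(\nu)$ for the label of a node $\nu$. Let $e^{2\pi i\gamma_{\nu,1}},\dots,e^{2\pi i\gamma_{\nu,r}}$ be the eigenvalues on $V$ of the monodromy around $\nu$. We orient the loop as in the following proof; the choice will not matter afterwards.

\begin{Prop}\label{prop:oneV}
For any numbers $\tau_S\in\frac1N\Z$, the class
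\[
\Xi=q\psi-\sum_E\sum_\nu\Bigl(\frac1r\sum_i\|\gamma_{\nu,i}-\tau_{S(\nu)}\|^2-\bigl(\tau_{S(\nu)}-u|S(\nu)|\bigr)^2\Bigr)\ell_\nu E
\]
on $Y'$ becomes effective after adding $O(1)\psi_j$.
\end{Prop}

\begin{proof}
Let $T_S$ be the divisor in the universal curve over $\Mbar_{0,n}$ formed by the $S$-sides of the fibers over $\Delta_S$. Its pull-back to $\ZZ$ is $N$ times a Cartier divisor. So we can define
\[
\EE=\EE_V\otimes\OO\Bigl(bx_j+\sum_S(\tfrac12-\tau_S)T_S\Bigr).
\]
Choose the integer $b$ so that the largest summand of $\EE$ on the general fiber has degree $-1$. By lemma \ref{lem:gaps}, all summands then have degree at least $-r$. Their average is $w=b-un=O(1)$. With the appropriate orientation, the ages of $\EE$ at $\nu$ are $\{\gamma_{\nu,i}+\frac12-\tau_{S(\nu)}\}$.

We first compute $c_1(R\pi_*\EE)$. Comparing $\EE_V$ with the flat bundle gives
\[
\ch\EE_V=r-2ur\sum_i(1-e^{-x_i/2}).
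\]
So with $\xi=c_1(\EE)/r$,
\[
\pi_*\bigl(\ch_2\EE-\tfrac12c_1(\EE)\,\omega\bigr)=\frac r2\Bigl(-q\psi+\pi_*\bigl(\xi(\xi-\omega)\bigr)\Bigr).
\]
For $i\ne j$ we have the relation $x_i-x_j+\sum_{S\ni i}T_S=\pi^*\psi_j$. It gives
\[
\xi=wx_j+\sum_Sy_ST_S-u(n-1)\pi^*\psi_j,\qquad y_S=\tfrac12-(\tau_S-u|S|).
\]
Now $\pi_*T_S^2=\pi_*(T_S\omega)=-\Delta_S$ and $\pi_*x_j^2=-\pi_*(x_j\omega)=-\psi_j$. The products $x_jT_S$, and $T_ST_{S'}$ for $S\ne S'$, push forward to zero. Hence
\[
\pi_*\bigl(\xi(\xi-\omega)\bigr)=\sum_Sy_S(1-y_S)\Delta_S-\bigl(2(w+1)un+O(1)\bigr)\psi_j.
\]
Insert this in (\ref{eq:GRR}) and use $y(1-y)=\frac14-(y-\frac12)^2$. The sheaf $\pi_*\EE$ is torsion free and generically zero, so it vanishes. We obtain
\begin{equation}\label{eq:R1}
c_1(R^1\pi_*\EE)=\frac r2\,\Xi+\bigl(r(w+1)un+O(1)\bigr)\psi_j.
\end{equation}

On the other hand, $\EE(rx_j)$ has no $H^1$ on the general fiber. So the map
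\[
\pi_*\bigl(\EE(rx_j)/\EE\bigr)\to R^1\pi_*\EE
\]
is generically surjective. Since $X$ has a section over $x_j$, the restriction of $\EE_V$ to $x_j$ is filtered by line bundles of class $0$ or $\psi_j/2$. The source is therefore filtered by line bundles of class $(-un+O(1))\psi_j$. In the induced filtration of $R^1\pi_*\EE$, each graded piece is either one of these line bundles or a torsion sheaf. The rank of $R^1\pi_*\EE$ is $-r(w+1)$. Hence its first Chern class is an effective class plus $\bigl(r(w+1)un+O(1)\bigr)\psi_j$. Comparing with (\ref{eq:R1}) proves the claim.
\end{proof}

\subsection{Summing over representations}
For a node with $k=k_\nu\le3$ and $m=m_\nu$, define
\[
\theta_\nu=\frac{16}m\sum_{i=0}^{m-1}\Bigl\|\frac im-\frac k4\Bigr\|^2.
\]
Then
\begin{equation}\label{eq:theta}
\theta_\nu=\frac43+\frac8{3m^2}\quad\text{if }k=2,\qquad\theta_\nu\ge1\quad\text{if }k=3.
\end{equation}
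The first is a direct summation. For the second, pair $i$ with $-i$ and use $\|x-\frac14\|+\|x-\frac34\|=\frac12$.

Put $\vartheta_\nu=\theta_\nu-k_\nu^2\eta$ if $k_\nu\le3$, and $\vartheta_\nu=0$ otherwise.

\begin{Cor}\label{cor:spl}
There is an effective class on $Y$ of the form
\[
\Dspl=\bigl(1-\eta+O(1/n)\bigr)\psi-\sum_E\sum_\nu\Bigl(1-\frac{k_\nu}n\Bigr)\vartheta_\nu\ell_\nu E.
\]
\end{Cor}

\begin{proof}
In proposition \ref{prop:oneV}, take $\tau_S=|S|/4$ if $|S|\le3$, and $\tau_S=u|S|$ otherwise. In the second case the subtracted term is effective, and we drop it. Now sum over all irreducible $V$ with weights $16r^2/|G|$.

We have $16q=1-\chi(g)^2/r^2$ and $16(k/4-uk)^2=k^2\chi(g)^2/r^2$. Column orthogonality gives $\sum_\chi\chi(g)^2=\eta|G|$. Finally, the eigenvalues of an element of order $m$ on the regular representation are equidistributed among the $m$-th roots of unity, which produces $\theta_\nu$.

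It remains to average over $j$. The smaller side of $\nu$ avoids $j$ for a fraction $1-k_\nu/n$ of the choices.
\end{proof}

\section{Kodaira dimension}\label{sect:main}

In sections \ref{sect:coeff}--\ref{sect:mainthm} we assume that $\lambda>9$ and $v>27$, and that $G$ is not generated by four elements of $c$ with central product. We fix $\mu$ with
\[
9<\mu<\min(\lambda,v/3).
\]

\subsection{The coefficients}\label{sect:coeff}
As $n\to\infty$, the coefficient of $\psi$ in $\frac1{2v}(\Dind+\mu\Dspl)$ tends to $\frac12$. We will subtract this class from $\kappa$. In view of proposition \ref{prop:ind}(1), we therefore give the node $\nu$ the weight
\begin{equation}\label{eq:b}
b_\nu=\frac{k_\nu}2-1+\frac{Q(f_\nu)+\mu\vartheta_\nu}{2v}.
\end{equation}

\begin{Lem}\label{lem:b}
\begin{enumerate}
\item If $k_\nu=2$, then $b_\nu\ge2/m_\nu$, strictly if $m_\nu\ge3$.
\item If $k_\nu=3$, then $b_\nu>\frac12+\frac13|f_\nu|^2$.
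\item If $k_\nu\ge4$, then $b_\nu\ge k_\nu/2-1$, strictly if $\Gamma_\nu\ne G$.
\item If $k_\nu=4$, then $b_\nu>\frac23+\frac13|f_\nu|^2$.
\end{enumerate}
\end{Lem}

\begin{proof}
We omit the index $\nu$. For $k\le3$ the terms with $\eta$ cancel, so that
\[
Q(f)+\mu\vartheta=(v-\mu)|f|^2-\langle f,Af\rangle+\mu\theta.
\]

For $k=2$, the function $f$ has value $2/m$ on the $m$ elements $(g_1g_2)^ig_1$ and is zero elsewhere. So $|f|^2=4/m$, and (\ref{eq:theta}) gives
\[
b=\frac2m+\frac1{2v}\Bigl(\frac{4\mu(m-1)(m-2)}{3m^2}-\langle f,Af\rangle\Bigr).
\]
For $m\le2$ both terms in the bracket vanish. For $m\ge3$ we have $\langle f,Af\rangle\le4(m-1)/m$ and $\mu(m-2)>3m$, so the bracket is positive.

In general $\langle f,Af\rangle\le k^2$ and $(v-\mu)/2v>1/3$. Then (2) follows from $\mu\theta>9$, and (4) follows from $8/v<1/3$. For (3), note that $Q(f)\ge0$, with equality only for constant $f$. In that case $\Gamma$ contains $c$.
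\end{proof}

\subsection{The contribution of a tail}
For a tail as in section \ref{sect:tails}, put
\[
\Sigma=\alpha+\sum_\nu b_\nu\ell_\nu,
\]
where the sum is over the nodes of the tail, including the one that attaches it.

\begin{Prop}\label{prop:tail}
If a tail has $k\ge3$ markings and its braid fixes its tuple, then $\Sigma>1$.
\end{Prop}

\begin{proof}
Let $\ell$, $b$, $f$ and $\Gamma$ refer to the attaching node. All weights are positive, so inner nodes only increase $\Sigma$. If there are none, then $\sigma$ is the rotation by $2\pi\ell$. We write $\rho=g_1g_2$ and let $m$ be its order.

\emph{Case $k\ge5$.} Here $b>1$, so by (\ref{eq:alphaell}) only $(\ell,h)=(\frac12,2)$ and $(\frac13,3)$ remain. In both cases $\gamma$ permutes the $h$ branches transitively, so $h$ divides $k$. Thus $k\ge6$, $b\ge2$, and there are inner nodes. Hence $\Sigma>\alpha+2\ell=1$.

\emph{Case $k=4$.} As $3\nmid k$, the only exception in (\ref{eq:alphaell}) is $(\ell,h)=(\frac12,2)$. Outside it, $\Sigma\ge\alpha+\ell\ge1$. Equality would require that there are no inner nodes, that $\Gamma=G$, and that $\ell\in\{1,\frac12,\frac14\}$. But then $\Theta$ is a power of $\sigma$, so $g_1g_2g_3g_4$ is central in $G$. This is excluded by assumption.

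Now let $(\ell,h)=(\frac12,2)$. The tail consists of two pairs, exchanged by $\gamma$, behind two nodes of the same length $\ell'$. The braid $\sigma$ is the exchange of the pairs times powers of $\sigma_1$ and $\sigma_3$, and
\[
\sigma^2=\Theta\,\sigma_1^{4\ell'}\sigma_3^{4\ell'}.
\]
The exchange moves $(g_1,g_2)$ to the last two places. So by (\ref{eq:sigma1}), invariance under $\sigma$ gives $(g_3,g_4)=(\rho^ig_1,\rho^ig_2)$ for some $i$. In particular $g_3g_4=\rho$, and $f$ is supported on the $m$ elements of $\langle\rho\rangle g_1$. Thus $|f|^2\ge16/m$. Moreover $\Theta$ multiplies each entry by $\rho^4$, so $m$ divides $4\ell'+4$. By lemma \ref{lem:b},
\[
\Sigma\ \ge\ \frac b2+\frac{4\ell'}m\ >\ \frac13+\frac8{3m}+\max\Bigl(0,1-\frac4m\Bigr)\ \ge\ 1.
\]

\emph{Case $k=3$.} Since $b>\frac12$, we are done if $\alpha+\ell/2\ge1$. This holds for $\ell\ge2$. If $h=3$, it also holds for $\ell=\frac23,\frac43,\frac32,\frac53$. If $h=2$, the two branches have different sizes, so $\ell$ is an integer. This leaves $h=3$ with $\ell\in\{\frac13,\frac12,1\}$, and $h=2$ with $\ell=1$.

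If $\ell=\frac13$, then for suitable generators $\sigma$ sends $(g_1,g_2,g_3)$ to $(*,g_1,g_2)$. So the three entries agree, $|f|^2=9$, and $\Sigma\ge b/3>1$.

In the other cases $\alpha+\ell=1$, and $\sigma$ or $\sigma^2$ equals $\Theta\sigma_1^{2\ell'}$. Here $\ell'$ is the length of the inner node, or $0$ if there is none. Invariance of the third entry shows that $g_3$ commutes with $\rho$. Invariance of the first two then reads
\[
g_3g_ig_3=zg_i\quad(i=1,2),\qquad z=\rho^{-2\ell'-2}.
\]
Conjugating twice gives $z^2=1$. Hence $z$ is central in $\Gamma$, and $m$ divides $4\ell'+4$. The $\Gamma$-class of $g_3$ lies in $\{g_3,zg_3\}$, and those of $g_1,g_2$ lie in $\langle\rho\rangle g_1$. Therefore $|f|^2\ge\frac12+\frac4m$ and $b>\frac23+\frac4{3m}$.

If $m\le4$, this gives $b>1$ and $\Sigma>1$. If $m>4$, then $\ell'>0$, so $\ell=1$ and
\[
\Sigma\ \ge\ b+\frac{2\ell'}m\ >\ \frac23+\frac4{3m}+\frac12-\frac2m\ >\ 1.\qedhere
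\]
\end{proof}

\subsection{Main theorem}\label{sect:mainthm}

\begin{Thm}\label{mainthm}
Let $G$ be a finite group generated by a conjugacy class $c$ of involutions with $\lambda>9$ and $v>27$. Assume that $G$ is not generated by four elements of $c$ with central product. Then for all sufficiently large $n$, every irreducible component of $H_n(G,c)$ is of general type.
\end{Thm}

\begin{proof}
For $\delta>0$, the class
\[
D=\frac1{2v}\bigl((1+\delta)\Dind+\mu\Dspl\bigr)
\]
is pseudoeffective. Since $\kappa$ is big, it suffices to show that $K_Y-\frac1n\kappa-D$ is effective.

By (\ref{eq:psikappa}), (\ref{eq:K}), proposition \ref{prop:ind} and corollary \ref{cor:spl}, this class equals $\sum_E(B_E-1)E$, where
\begin{equation}\label{eq:BE}
B_E=a_E+\sum_\nu b'_\nu\ell_\nu+\frac{1+\delta}{2v}\Bigl(W_E-\sum_\nu\ell_\nu Q(f_\nu)\Bigr)
\end{equation}
and
\[
b'_\nu=\Bigl(\frac12-\frac{\delta Q_0}{2v}+O\Bigl(\frac1n\Bigr)\Bigr)p(k_\nu)-1+\frac1n
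+\frac{(1+\delta)Q(f_\nu)+\mu(1-k_\nu/n)\vartheta_\nu}{2v}.
\]
The first and last terms of (\ref{eq:BE}) are non-negative.

\emph{Choice of $\delta$ and $n$.} Nodes with $k_\nu<125$ have only finitely many possible weights $b_\nu$, all positive. In a tail with fewer than $125$ markings, the lengths have bounded denominators. So for such tails $\Sigma$ takes only finitely many values below $2$. Hence there is $\delta_0>0$ such that proposition \ref{prop:tail} gives $\Sigma\ge1+\delta_0$ for all of them.

For $k_\nu<125$ we have
\[
b'_\nu=b_\nu+\frac\delta{2v}\bigl(Q(f_\nu)-k_\nu Q_0\bigr)+O(1/n).
\]
If $k_\nu=2$, the bracket equals $2Q_0>0$ for $m_\nu=1$, and $2\mu\eta>0$ for $m_\nu=2$. These are the two cases where lemma \ref{lem:b}(1) is not strict. Also $p(k)\ge k/2$ for all $k\le n/2$. So we can choose $\delta$ small, and then $n$ large, independently of $Y$ and $E$, such that
\begin{enumerate}
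\item[(a)] $b'_\nu\ge2/m_\nu$ if $k_\nu=2$;
\item[(b)] $b'_\nu\ge b_\nu/(1+\delta_0)$ if $k_\nu<125$;
\item[(c)] $b'_\nu\ge k_\nu/5-1\ge24$ if $k_\nu\ge125$.
\end{enumerate}
In particular, all $b'_\nu$ are bounded below by a positive constant independent of $n$.

\emph{Proof that $B_E\ge1$.} Suppose $B_E<1$. Then $a_E<1$, so by (c) and lemma \ref{lem:age}(2) all nodes have $k_\nu<125$. Let $C_0$ be the unique component of $C_E$ that lies on the larger side of every node. It is preserved by $\gamma$ and has at least $n/125$ special points. For large $n$, lemma \ref{lem:age}(1) shows that $\gamma$ acts trivially on it.

Each node on $C_0$ is thus a $\gamma$-orbit, and has length at least $1/24$. As $\sum b'_\nu\ell_\nu<1$, there are $O(1)$ such nodes. So $C_0$ carries $n-O(1)$ markings, and we are in the setting of section \ref{sect:tails}. Likewise $\sum\ell_\nu Q(f_\nu)=O(1)$, and so $W_E=O(1)$ by (\ref{eq:BE}). For large $n$, proposition \ref{prop:ind}(2) now shows that the preimage of $C_0$ is connected. By lemma \ref{lem:fixed}, the braid of each tail fixes its tuple.

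If there is no tail, then $C_E$ is smooth and $\gamma=1$, so $a_E\ge1$. If some tail has two markings, its braid is $\sigma_1^{2\ell_\nu}$. Then $m_\nu$ divides $2\ell_\nu$ by (\ref{eq:sigma1}), and $b'_\nu\ell_\nu\ge1$ by (a). If some tail has at least three markings, then (\ref{eq:alpha}) and (b) give $B_E\ge\Sigma/(1+\delta_0)\ge1$. Each case contradicts $B_E<1$.
\end{proof}

\begin{Cor}\label{maincor}
The conclusion of theorem \ref{mainthm} holds if $|c|>23328$ and $G/Z(G)$ is not generalized dihedral. It holds for every class of involutions in all but finitely many non-abelian finite simple groups.
\end{Cor}

\begin{proof}
Since $23328=32\cdot9^3$, proposition \ref{prop:gap} gives $\lambda>9$ and $v>27$. Suppose four elements of $c$ with central product generate $G$. Then $G/Z(G)$ is a quotient of
\[
\langle g_1,\dots,g_4\mid g_i^2,\ g_1g_2g_3g_4\rangle\cong\Z^2\rtimes\{\pm1\},
\]
so it is generalized dihedral. Finally, a non-abelian simple group is generated by any class $c$ of involutions and acts faithfully on it. So only finitely many such groups have a class with $|c|\le23328$.
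\end{proof}

\subsection{Remarks on the hypotheses}
Some lower bound on $c$ is needed, as the unirational cases $G=S_d$, $d\le5$, show. We do not claim that our constants are optimal, and theorem \ref{mainthm} applies to much smaller classes than the corollary. For example, let $G=\mathrm{SL}_2(2^a)$ with $a\ge3$. The graph is complete multipartite, with $\lambda=v=2^a(2^a-1)$, so the theorem applies.

The condition on four generators is used only in the case $k=4$ of proposition \ref{prop:tail}. We do not know whether it is necessary.

A variety that is generically finite over one of general type is of general type. So the conclusion extends to Hurwitz spaces for any finite group surjecting onto $G$, with local monodromies of any order that map into $c$. We do not treat other classes of elements of order greater than two.

\appendix

\section{Combinatorics of the non-commuting graph}

\subsection{Generating sets}
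Let $G$ be a non-abelian finite group generated by a conjugacy class $c$ of involutions. Let $a$ be the least number of elements of $c$ that generate $G$.

\begin{Lem}\label{lem:outside}
For every proper subgroup $M\subset G$, we have $|c\setminus M|\ge a$ and $|c\setminus M|\ge|c|/a$.
\end{Lem}

\begin{proof}
The subgroup generated by $c\setminus M$ is normalized by $c\cap M$ and by $c\setminus M$, so it is normal. It contains an element of $c$, hence equals $G$. This gives the first bound. For the second, fix a generating set of $a$ elements of $c$. Each of its conjugates meets $c\setminus M$, and we average over $G$.
\end{proof}

\begin{Lem}\label{lem:a}
We have $a^3\le4|c|^2$.
\end{Lem}

\begin{proof}
Choose $s=\lfloor a/2\rfloor$ independent uniformly random elements of $c$, one at a time. Follow the orbit of a fixed $h\in c$ under conjugation by the subgroup generated so far. As long as this orbit is not all of $c$, its setwise stabilizer is a proper subgroup. By lemma \ref{lem:outside}, the next element then enlarges the orbit with probability at least $\epsilon=a/|c|$.

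So the size of the final orbit stochastically dominates $1+Z$, where $Z$ is binomial with parameters $s$ and $\epsilon$. The expectation of $1/(1+Z)$ is at most $1/((s+1)\epsilon)$. Summing over $h$, the expected number of orbits is at most $|c|^2/((s+1)a)$.

The chosen elements, together with one element from each orbit, generate $G$. Hence $a-s\le|c|^2/((s+1)a)$, and both $a-s$ and $s+1$ are at least $a/2$.
\end{proof}

\subsection{The spectral gap}

\begin{Prop}\label{prop:gap}
We have $v\ge|c|^{1/2}$ and $\lambda\ge|c|/2a\ge(|c|/32)^{1/3}$.
\end{Prop}

\begin{proof}
The first bound is lemma \ref{lem:outside} applied to the centralizer of an element of $c$.

Let $V$ be a non-trivial irreducible representation, with character $\chi$. The fixed spaces of $a$ generators intersect in zero, so the $(-1)$-eigenspace of $g\in c$ has dimension at least $\dim V/a$. Hence $\sum_{x\in c}(1-x)$ acts on $V$ by the scalar
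\[
|c|\bigl(1-\chi(g)/\chi(1)\bigr)\ge2|c|/a.
\]
Since $G$ is transitive on $c$, every $f\in\R^c$ with sum zero therefore satisfies
\[
\frac{4|c|}a\,|f|^2\le\sum_{g,x\in c}\bigl(f(g)-f(xgx)\bigr)^2.
\]
Only adjacent pairs $(g,x)$ contribute, and $(g,x)\mapsto(xgx,x)$ permutes these pairs. Moreover
\[
\bigl(f(g)-f(xgx)\bigr)^2\le2\bigl(f(g)-f(x)\bigr)^2+2\bigl(f(x)-f(xgx)\bigr)^2.
\]
So the right-hand side is at most $8\langle f,(v-A)f\rangle$. This gives $\lambda\ge|c|/2a$, and the last inequality is lemma \ref{lem:a}.
\end{proof}

\end{document}
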